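\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Poisson statistics of L\'evy matrices]{Poisson statistics of L\'evy matrices throughout the localized phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a large symmetric matrix whose independent entries are symmetric $\al$-stable, $\al\in(0,1)$, or more generally are Gaussian variance mixtures with the same tail. We prove that the local eigenvalue statistics are Poisson, and that the eigenvectors are localized on finitely many coordinates, at every non-zero energy where the mobility-edge function of Tarquini, Biroli and Tarzia is less than one. This is the localized half of their prediction. The proof rests on a dimension-free bound for the density of a quadratic form in heavy-tailed variables. That bound also gives Wegner and Minami estimates on all scales for every $\al\in(0,2)$.
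\end{abstract}

\maketitle

\section{Introduction}

Since the work of Wigner and Anderson, a large disordered system has been expected to behave in one of two ways. Either its eigenvectors are extended and its eigenvalues repel, or its eigenvectors are localized and its eigenvalues are asymptotically independent. L\'evy matrices, introduced by Cizeau and Bouchaud \cite{CB}, are among the few models where the boundary between the two regimes is explicit. For stable index $\al\in(0,1)$, Tarquini, Biroli and Tarzia \cite{TBT} predicted GOE statistics near an energy $E$ if $\Lambda(E)>1$, and Poisson statistics with localized eigenvectors if $\Lambda(E)<1$. The function $\Lambda$ is recalled in Section \ref{s2}.

The limiting spectral measure is well understood \cite{BAG,BDG,BCC}. Delocalization in parts of the spectrum was proved in \cite{BG13,BG17}, and GOE statistics in parts of it in \cite{ALY}. Less is known in the other regime. A weak form of localization was obtained in \cite{BG13} for $\al<2/3$ and large energies. The closest work to ours is that of Aggarwal, Bordenave and Lopatto \cite{ABL}. They prove delocalization where $\Lambda>1$, localization in the two unbounded components of $\{\Lambda<1\}$, and uniqueness of the mobility edge for $\al$ near $0$ or $1$. Their notion of localization concerns an average over a spectral window that shrinks only after the dimension $n$ has tended to infinity, so it does not reach the scale of the eigenvalue spacing. To our knowledge, Poisson statistics have been proved only for the extreme eigenvalues, which are of order $n^{1/\al}$ \cite{Sos,ABP}. The classical route to Poisson statistics, through the estimates of Wegner \cite{Weg} and Minami \cite{Min}, averages over the diagonal entries. In a L\'evy matrix these have the negligible size $n^{-1/\al}$.

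Our objective is to prove Poisson statistics and localization of individual eigenvectors at every $E\ne0$ with $\Lambda(E)<1$. We do not require $E$ to lie in an unbounded component of that set.

There are two main ingredients. The first replaces diagonal disorder by averaging over the scale of a row. Its idea comes from Ivanenko, Kulik and Masuda \cite{IKM}, who bounded the score for the scale parameter of a locally stable process, uniformly in a nuisance noise. They balanced the sum of the jumps against the sum of their squares, keeping the large jumps in both. We apply this balance to the characteristic function of a quadratic form, with the rest of the matrix in the role of the nuisance. The second ingredient is the fractional moment method \cite{AM}, with the transfer operator of \cite{AAT,TBT,ABL}. We test this operator against a harmonic function, which removes the need to know beforehand that the resolvent is nearly real.

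We do not treat the GOE side of the prediction, the critical case $\Lambda(E)=1$, or entries that are not Gaussian mixtures.

\medskip

Section \ref{s2} states the results. Section \ref{s3} proves them, using a density bound established in Section \ref{s4} and limit theorems for a single row established in the Appendix.

\section{Main results}\label{s2}

Let $\al\in(0,2)$ and $\beta=\al/2$. Let $X=\sqrt a\,g$, where $g$ is standard normal and $a>0$ is independent of $g$. We assume:
\begin{itemize}
\item[\textbf{H1.}] $\P(a>x)\sim x^{-\beta}/\E|g|^\al$ as $x\to\infty$;
\item[\textbf{H2.}] $\E a^{-1/2}<\infty$.
\end{itemize}
The constant in \textbf{H1} gives the usual normalization $\P(|X|>x)\sim x^{-\al}$.

\begin{ex}[Stable entries]
If $a$ is a positive $\beta$-stable variable with a suitable scale, then \textbf{H1}, \textbf{H2} hold and $X$ is symmetric $\al$-stable.
\end{ex}

\begin{ex}[Student entries]
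If $1/a$ has a gamma law with shape $\beta$ and a suitable scale, then \textbf{H1}, \textbf{H2} hold and $X$ is a multiple of a Student variable with $\al$ degrees of freedom.
\end{ex}

Let $X_{ij}=X_{ji}=\sqrt{a_{ij}}\,g_{ij}$, $i\le j$, be independent copies of $X$, and put
$$H=(n^{-1/\al}X_{ij})_{i,j=1}^n.$$
Denote its eigenvalues by $\la_k$, its unit eigenvectors by $\psi_k$, and the number of eigenvalues in $I$ by $N(I)$.

All powers are principal. For $r>0$, $\Im z>0$ and $y\in\C$ put
$$
\Psi_r(z,y)=\frac1{\Gamma(r)}\int_0^\infty t^{r-1}\exp\big(itz-\Gamma(1-\beta)t^\beta y\big)\,dt .
$$
Expansion in powers of $y$ shows that $\Psi_r$ is entire in $y$ and continues analytically in $z$ across $\R\setminus\{0\}$, with $\Psi_r(z,0)=(-iz)^{-r}$. Let $\K$ be the closed sector $|\arg y|\le\pi\beta/2$. We use the following known facts \cite{BAG,BDG,BCC,BG13}. There is a unique analytic map $y(\cdot)$ from the upper half-plane to $\K$ such that
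\begin{equation}\label{fix}
y(z)=\Psi_\beta(z,y(z)).
\end{equation}
It extends continuously to $\R\setminus\{0\}$. The limiting spectral measure of $H$ has density $\rho(E)=\pi^{-1}\Re\Psi_1(E,y(E))$ at $E\neq0$.

For $\al<s\le1$ and $E\ne0$ put
$$
\ell=\frac{\Gamma(\al)}\pi\Psi_\al(E,y(E)),\qquad
K_s=\frac\al2\,\Gamma\Big(\frac{s-\al}2\Big)\Gamma\Big(1-\frac{s+\al}2\Big).
$$
Let $\Lambda(E,s)$ be the non-negative root of
\begin{equation}\label{Lam}
\Lambda^2-2K_s\sin\frac{\pi\al}2\,(\Re\ell)\,\Lambda-K_s^2\Big(\sin^2\frac{\pi s}2-\sin^2\frac{\pi\al}2\Big)|\ell|^2=0 .
\end{equation}
Then $\Lambda(E):=\Lambda(E,1)$ is the function of \cite{TBT,ABL}.

\begin{thm}\label{thm1}
Let $\al\in(0,1)$, assume \textbf{H1} and \textbf{H2}, and let $E\ne0$ satisfy $\Lambda(E)<1$.
\begin{enumerate}
\item The point process $\sum_k\delta_{n(\la_k-E)}$ converges in law to the Poisson process on $\R$ with intensity $\rho(E)\,dx$.
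\item There is $C<\infty$ such that, for any intervals $I_n$ of positive length shrinking to $E$ and any $u\in(0,1)$,
$$
\limsup_{n\to\infty}\frac1{n|I_n|}\,\E\sum_{\la_k\in I_n}\sum_{i=1}^n\psi_k(i)^2\,1_{\{\psi_k(i)^2\le u\}}\le Cu^{\al/4}.
$$
\end{enumerate}
\end{thm}

\begin{rem}
The intervals in (2) may shrink arbitrarily fast. The proof gives $\E N(I_n)\sim\rho(E)n|I_n|$. Thus (2) says that, on average, an eigenvector has all but $O(u^{\al/4})$ of its mass on at most $1/u$ coordinates.
\end{rem}

\begin{rem}\label{r2}
By \eqref{fix}, $y(E)\neq0$. Hence $\exp(-\Gamma(1-\beta)t^\beta y(E))$, $t>0$, is the characteristic function of a real $\beta$-stable variable $T$. Its density at $-E$ is $\rho(E)$, and
$$\Psi_r(E,y(E))=\E\big(-i(E+T)\big)^{-r},\qquad 0<r<1.$$
In particular $|\arg\ell|\le\pi\al/2$. For $r=\beta$ this formula and \eqref{fix} exclude a one-sided $T$, so $\rho(E)>0$. Finally, \eqref{ball}, Proposition \ref{row}(2) and \textbf{A1} below give $|\ell|\le C|E|^{-\al}$. Thus the theorem applies in particular to all large $|E|$.
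\end{rem}

The eigenvalue counting bounds used in the proof hold in greater generality, uniformly over the scales of the entries.

\begin{thm}\label{thm2}
Let $\al\in(0,2)$, assume \textbf{H1} and \textbf{H2}, and replace $H$ by $(\sigma_{ij}X_{ij})_{i,j=1}^n$ with arbitrary $\sigma_{ij}=\sigma_{ji}>0$. Then for every interval $I$ and every integer $r\ge1$,
$$
\E\, N(I)(N(I)-1)\cdots(N(I)-r+1)\le\Big(Cn\int_I\frac{dx}{|x|}\Big)^r,
$$
where $C$ depends only on the law of $a$.
\end{thm}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{s3}

\subsection{Outline and preliminaries}

A \emph{block} is a principal $k\times k$ submatrix of $H$, with the normalization $n^{-1/\al}$ unchanged. The following notation applies to any block; unless we say otherwise, $k=n$. Write
$$
H=\begin{pmatrix}H_{11}&h^\top\\ h&H'\end{pmatrix},\qquad h_j=\sqrt{b_j}\,g_j,\quad b_j=n^{-2/\al}a_{1j}.
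$$
Let $\E'$ denote expectation given $H'$. Let $\mu_l,\phi_l$ be the eigenvalues and unit eigenvectors of $H'$, and $w_l=\langle h,\phi_l\rangle^2$. Put
$$
G=(H-z)^{-1},\quad M=(H'-z)^{-1},\quad Q=h^\top Mh,\quad m_j=-iM_{jj},
$$
$$
\zeta=-i(z-H_{11}+Q),\qquad Y=\frac1n\sum_j(-iG_{jj})^\beta\in\K .
$$
A prime marks the same quantity for $H'$. For $\Im z>0$ we have $\Re\zeta>0$, $\Re m_j>0$ and
\begin{equation}\label{schur}
-iG_{11}=\zeta^{-1},\qquad G_{1j}=-G_{11}(Mh)_j,\qquad\sum_j|G_{1j}|^2=\frac{\Im G_{11}}{\Im z}.
\end{equation}
Since $G_{jj}-M_{jj}=G_{1j}^2/G_{11}$, with the convention $M_{11}=0$, it follows that
\begin{equation}\label{rank}
\sum_j|G_{jj}-M_{jj}|\le\frac2{\Im z},\qquad |Y-Y'|\le C(n\Im z)^{-\beta}.
\end{equation}
By \textbf{H1}, $\P(b_j>x)\le Cn^{-1}x^{-\beta}$ for all $x>0$. Hence
\begin{equation}\label{tail}
\E\min\{(xb_j)^{r_1},(xb_j)^{r_2}\}\le Cn^{-1}x^\beta,\qquad 0\le r_1<\beta<r_2 .
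\end{equation}

Almost surely the $\la_k$ are the solutions of $\la+Q(\la)=H_{11}$, and
$$\psi_k(1)^{-2}=1+\|M(\la_k)h\|^2=1+Q'(\la_k),$$
where here $Q'$ is the derivative. Let $f$ be the density of $H_{11}$, and put $f_\la=f(\la+Q(\la))$. Changing variables from $H_{11}$ to $\la$ between consecutive poles of $Q$, we get the spectral averaging formula
\begin{equation}\label{avg}
\E'\sum_k\psi_k(1)^2\,\Theta(\la_k,h,H')=\int_\R\E'\big[f_\la\,\Theta(\la,h,H')\big]\,d\la,\qquad\Theta\ge0 .
\end{equation}

The density $f$ is of order $n^{1/\al}$ near the origin. The following bound, proved in Section \ref{s4}, shows that averaging over $h$ removes this singularity.

\begin{prop}\label{key}
Let $\al\in(0,2)$. Let $h_j=\sigma_j\sqrt{a_j}\,g_j$ be independent multiples of $X$, and let $Q=h^\top Mh$ with any real symmetric matrix $M$. Let $f$ and $\chi$ be the density and the characteristic function of $\sigma_0X$, $\sigma_0>0$. Put $F(t)=\E[e^{itQ}\mid(a_j)]$. Then for all $j$, $\la\ne0$ and $T\geq0$,
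\begin{gather}
\E\big[(1+g_j^2)f(\la+Q)\mid a_j\big]\le C/|\la|,\label{key1}\\
\Big|\E f(\la+Q)-\frac1\pi\Re\int_0^Te^{i\la t}\chi(t)\,\E F(t)\,dt\Big|\le\frac C{|\la|}\,\E|F(T)|.\label{key2}
\end{gather}
The constant $C$ depends only on the law of $a$.
\end{prop}

We have $|\zeta|\ge|\Re z-H_{11}+h^\top(\Re M)h|$. Therefore \eqref{key1} gives, for $\Im z\ge0$, $u>0$ and $0<r<1$,
\begin{equation}\label{ball}
\E'\big[(1+g_j^2)1_{\{|\zeta|\le u\}}\mid b_j\big]\le\frac{Cu}{|\Re z|},\qquad
\E'\big[(1+g_j^2)|\zeta|^{-r}\mid b_j\big]\le\frac{C_r}{|\Re z|^r}.
\end{equation}

From now on $\al<1$, except in Sections \ref{s34} and \ref{s4}. For $s\in(\al\vee(1-\al),1)$ put
$$\theta=\frac{s-\al}2,\qquad p=\frac{s+\al}2\in\Big(\frac12,1\Big).$$
The next statement is proved in the Appendix. In it, $B$ denotes the beta function.

\begin{prop}\label{row}
For $\Im z>0$, $|\Re z|\ge c>0$, $r\in(1/2,1)$ and any $H'$,
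\begin{equation}\label{crude}
\E'\big[|\zeta|^{-r}|h_j|^s\big]\le Cn^{-1}|m_j|^{-\theta}.
\end{equation}
Next, let $z=z_n\to z_\infty$ with $\Re z_\infty\ne0$ and $n\Im z\to\infty$. Let $H'=H'_n$ be deterministic, of size less than $n$, with $n^{-1}\Im\tr M\le C$ and $Y'\to y$. Put $Q^d=\sum_jM_{jj}h_j^2$ and $F^d(t)=\E[e^{itQ^d}\mid(b_j)]$. Then:
\begin{enumerate}
\item $Q-Q^d\to0$ in probability, and for $t>0$
$$\E F^d(t)\to e^{-\Gamma(1-\beta)t^\beta y},\qquad\limsup\E|F^d(t)|\le e^{-ct^\beta|y|};$$
\item $\E\zeta^{-r}\to\Psi_r(z_\infty,y)$ for $0<r<1$;
\item uniformly in $j$,
$$n|m_j|^\theta\,\E\big[\zeta^{-p}|h_j|^s\big]-\beta B(\theta,\al)\Psi_\al(z_\infty,y)e^{-i\theta\arg m_j}\to0 .$$
\end{enumerate}
\end{prop}

Fix $E$ as in Theorem \ref{thm1}. By continuity we can fix $s\in(\al\vee(1-\al),1)$ with $\Lambda(E,s)<1$. Put
$$
\eps=\beta(1-s)/20,\qquad\delta=\al\eps/100,\qquad\eta=n^{-1+\delta}.
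$$
Let $\la=\la(n)\to E$ be any real sequence, let $z=\la+i\eta$, and put $S_x=\sum_y|G_{xy}(z)|^s$. We shall prove the following assertions for large $n$, with constants that do not depend on the sequence.

\begin{itemize}
\item[\textbf{A1}] There are $\gamma_n\to0$ such that, for each block of size $k\ge n-\log^2n$, with probability at least $1-n^{-10}$,
$$n^{-1}\Im\tr G(z)\le C,\qquad|Y(z)-y(E)|\le\gamma_n .$$
\item[\textbf{A2}] $\E S_1\le C$ for blocks of size $k\ge n-2$.
\item[\textbf{A3}] $\E[f_\la1_{\mathcal B}]\to0$, where $\mathcal B=\big\{\sum_{|\mu_l-\la|\le\eta}w_l\ge n^{-2-2\delta}\big\}$.
\item[\textbf{A4}] $\E'f_\la\to\rho(E)$ in $L_1$.
\end{itemize}

Assertion \textbf{A1} does not use $\Lambda(E)<1$. We use Theorem \ref{thm2} freely, since its proof in Section \ref{s34} needs only \eqref{avg} and \eqref{key1}. In particular, for every real $x$ near $E$,
\begin{equation}\label{gap}
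\P\Big(\min_l|\mu_l-x|<n^{-1-\delta}\Big)\le Cn^{-\delta}.
\end{equation}
Note also that $\E'f_\la\le C$. Thus an $H'$-measurable event of vanishing probability remains negligible under the weight $f_\la$.

\subsection{Proofs of \textbf{A1}--\textbf{A4}}

\subsubsection{Proof of \textbf{A1}}

We use a variant of Stein's method for concentration \cite{Cha}.

\begin{lem}\label{conc}
Let $u,\xi$ be integrable, with $\E u\varphi(u)=\E\xi\varphi(u)$ for every bounded Borel $\varphi$. Suppose that $|u-u'|\le\Delta$ for a function $u'$ of $H'$, that $\E'|\xi|\le K$, and that $\P(\E'\xi>\gamma)\le b$, where $\gamma>0$. Then
$$\P(u>3\gamma)\le2e^{-c/\Delta}+2Kb/\gamma,\qquad c=c(K,\gamma)>0 .$$
\end{lem}

\begin{proof}
Let $L=2(K+\gamma)/\gamma$ and $x\ge2\gamma$. Let $\varphi$ increase linearly from $0$ to $1$ on $[x,x+L\Delta]$ and be constant on either side. Then $|\varphi(u)-\varphi(u')|\le L^{-1}1_{\{u'>x-\Delta\}}$. Replacing $\varphi(u)$ by $\varphi(u')$, conditioning on $H'$, and replacing back, we obtain
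$$
2\gamma\,\E\varphi(u)\le\E\xi\varphi(u)\le\gamma\,\E\varphi(u)+\frac{K+\gamma}L\,\P(u>x-2\Delta)+Kb .
$$
Hence $\P(u>x+L\Delta)\le\frac12\P(u>x-2\Delta)+Kb/\gamma$. Iterate this $\lfloor\gamma/((L+2)\Delta)\rfloor$ times.
\end{proof}

Let $k=n$, and let the spectral parameter $\tilde z$ range over the segment $\la+i[\eta,1]$. First take
$$u=\frac1n\sum_j\big(\Im G_{jj}+|G_{jj}|^\beta\big),\qquad\xi=\Im G_{11}+|G_{11}|^\beta.$$
The identity required in the lemma holds by exchangeability, and \eqref{rank} allows $\Delta=Cn^{-\delta\beta}$. By \eqref{avg} and \eqref{key1}, $\E'\Im G_{11}$ is the Poisson integral of a probability density bounded by $C/|x|$. Together with \eqref{ball}, this gives $\E'\xi\le C$. Thus $u\le C$ and $u'\le C$ outside an event of probability at most $\exp(-n^{\delta\beta/2})$.

Next, for $\omega\in\{\pm1,\pm i\}$ take
$$u=\Re\,\omega\big(Y-\Psi_\beta(\tilde z,Y)\big),\qquad\xi=\Re\,\omega\big(\zeta^{-\beta}-\Psi_\beta(\tilde z,Y)\big).$$
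The function $\Psi_\beta(\tilde z,\cdot)$ is bounded and Lipschitz on $\K$, uniformly in $\tilde z$. This follows from analyticity for $|y|\le2$ and from the integral formula for $|y|\ge1$. So $\Delta=Cn^{-\delta\beta}$ is again allowed, and $\E'|\xi|\le C$. When $H'$ satisfies the bound of the preceding paragraph, Proposition \ref{row}(2) and a subsequence argument give $\E'\xi=o(1)$ uniformly.

Apply the lemma, take a union bound over a polynomially fine grid of the segment, and use $\|\partial_{\tilde z}G\|\le n^2$. We obtain events $\Omega_n$ of probability at least $1-n^{-10}$ on which
\begin{equation}\label{approx}
n^{-1}\Im\tr G(z)\le C,\qquad\sup_{\tilde z}|Y(\tilde z)-\Psi_\beta(\tilde z,Y(\tilde z))|=o(1),
\end{equation}
with a deterministic $o(1)$.

Take any sequence of matrices from $\Omega_n$. The analytic functions $Y$ form a normal family. By \eqref{approx} and analytic continuation, every limit solves \eqref{fix}. Hence $Y\to y(\cdot)$ locally uniformly in the upper half-plane.

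The entire function $v\mapsto v-\Psi_\beta(E,v)$ does not vanish at $0$. So there are arbitrarily small circles centred at $y(E)$ on which it has no zero. Fix one. For small $\eta_*>0$, the point $y(E+i\eta_*)$ lies inside the circle, and $|v-\Psi_\beta(\tilde z,v)|$ is bounded below for $v$ on the circle and $|\tilde z-E|\le2\eta_*$. By \eqref{approx}, for large $n$ the curve $Y(\la+it)$, $\eta\le t\le\eta_*$, cannot cross the circle. Therefore $Y(z)\to y(E)$, uniformly on $\Omega_n$.

The assertion for smaller blocks follows by applying \eqref{rank} at most $\log^2n$ times.

\subsubsection{Proof of \textbf{A2}}

We first construct a test function. For $\kappa\in\C$ and $|\varphi|\le\pi/2$ put
$$
v(\varphi)=\Re(\kappa e^{ip\varphi}),\qquad\tilde v(\varphi)=K_s\sin(\pi p)\Re(\kappa\ell e^{-i\theta\varphi}).
$$
By the reflection formula, $K_s\sin(\pi p)\,\ell=\beta B(\theta,\al)\Psi_\al(E,y(E))$. The values $v_\pm=v(\pm\pi/2)$ determine $\kappa$, and
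$$
v(\varphi)\sin\pi p=v_+\sin p(\pi/2+\varphi)+v_-\sin p(\pi/2-\varphi).
$$
Since $|\arg\ell|\le\pi\al/2$ and $\al+\theta=p$, each $\tilde v(\varphi)$ is a non-negative multiple of a value of $v$ on $[-\pi/2,\pi/2]$. Hence the linear map $\mathcal T:(v_+,v_-)\mapsto(\tilde v(\pi/2),\tilde v(-\pi/2))$ has non-negative entries.

In the coordinates $(\Re\kappa,\Im\kappa)$, the map $\mathcal T$ is multiplication by $\ell$ followed by the matrix
$$
2K_s\operatorname{diag}\Big(\sin\frac{\pi p}2\cos\frac{\pi\theta}2,\ -\cos\frac{\pi p}2\sin\frac{\pi\theta}2\Big).
$$
Its characteristic equation is therefore \eqref{Lam}. By the Perron--Frobenius theorem its spectral radius is $\Lambda(E,s)$.

Fix $\Lambda(E,s)<\Lambda_1<\Lambda_2<1$, and choose $\kappa$ so that $(v_+,v_-)^\top=(\Lambda_1-\mathcal T)^{-1}(1,1)^\top$. Then $v\ge c>0$ and $\tilde v\ge0$ on the interval, and $\tilde v\le\Lambda_1v$ at its endpoints. Moreover,
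$$\big(v^2(\tilde v/v)'\big)'=(p^2-\theta^2)v\tilde v\ge0 .$$
Thus $\tilde v/v$ is a convex function of $\int v^{-2}d\varphi$, and
\begin{equation}\label{super}
\tilde v\le\Lambda_1v\quad\text{on }[-\pi/2,\pi/2].
\end{equation}

Since $s<1$, \eqref{schur} gives
\begin{equation}\label{SV}
S_1\le|\zeta|^{-s}V,\qquad V:=1+\sum_j|h_j|^sS_j' .
\end{equation}
For a block of size $k$ put
$$u_k=\E\big[|G_{11}|^{-\theta}v(\arg(-iG_{11}))S_1\big].$$
By \eqref{schur} and \eqref{SV}, $u_k\le\E[\Re(\kappa\zeta^{-p})V]$. H\"older's inequality and \eqref{schur} also give the deterministic bound
\begin{equation}\label{det}
|G_{11}|^{-\theta}S_1\le n\eta^{-s/2}|G_{11}|^\beta\le n^2 .
\end{equation}

Let $k-1\ge n-\log^2n$. If $H'$ satisfies the bounds of \textbf{A1}, then Proposition \ref{row}(3) and \eqref{super} give, for large $n$ and all $j$,
$$
\E'\big[\Re(\kappa\zeta^{-p})|h_j|^s\big]\le n^{-1}\Lambda_2|m_j|^{-\theta}v(\arg m_j).
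$$
For other $H'$ we use \eqref{crude} and \eqref{det}. Bounding $\E|\zeta|^{-p}$ by \eqref{ball}, we obtain
$$u_k\le C+\Lambda_2u_{k-1}+Cn^{-8}.$$
Iterate this about $\log^2n$ times, and end with \eqref{det}. This shows that $u_k\le C$ for $k\ge n-3$. Finally, \eqref{SV}, \eqref{ball} and \eqref{crude} with $r=s$ give $\E S_1\le C+Cu_{k-1}$.

\subsubsection{Proof of \textbf{A3}}

Put $q=\beta/s<1$ and $U_j=b_j^{s/2}S_j'$. Separating the summands of $V$ that exceed $1$ from the others, we get
$$V^q\le2+\sum_j(1+g_j^2)\min(U_j,U_j^q).$$
By \eqref{tail}, $\E'\min(U_j,U_j^q)\le Cn^{-1}(S_j')^{\al/s}$. Thus \textbf{A2}, \eqref{ball} and \eqref{key1} give, for blocks of size $k\ge n-1$ and $0<r<1$,
\begin{equation}\label{V}
\E V^q+\E\big[|\zeta|^{-r}V^q\big]+\E\big[f_\la V^q\big]\le C_r .
\end{equation}

We claim that, with probability tending to one,
\begin{equation}\label{vec}
\sum_x|\phi_l(x)|^s\le n^{1-s-\eps/3}\quad\text{whenever }|\mu_l-\la|\le\eta .
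\end{equation}
Since $\phi_l=(\mu_l-z)M(z)\phi_l$, the left-hand side is at most
$$(2\eta)^s\sum_x|\phi_l(x)|^sS_x'.$$
By \textbf{A2}, $\sum_xS'_x\le n^{1+\delta}$ with probability tending to one. The indices with $|\phi_l(x)|\le n^{-\eps}$ then contribute at most $2n^{1-s-\eps/2+2\delta}$.

There are at most $n^{2\eps}$ other indices, and each satisfies
$$|M_{xx}|\ge\Im M_{xx}\ge n^{-2\eps}/(2\eta).$$
Let $V'_x$ be the variable in \eqref{SV} for the block $H'$ and its row $x$, so that $S'_x\le\eta^{-s}V'_x$. Put $\gamma=(1-s)/2$; then $\gamma\ge\gamma q\ge10\eps$. By \eqref{V} with $r=1-\eps$, the probability that some $x$ has both $|M_{xx}|\ge n^{-2\eps}/(2\eta)$ and $V'_x\ge n^\gamma$ is at most
$$Cn(\eta n^{2\eps})^{1-\eps}n^{-\gamma q}\le Cn^{-6\eps}.$$
Outside this event the remaining indices contribute at most $2n^{2\eps+\gamma}\le2n^{1-s-8\eps}$. This proves \eqref{vec}.

Let $\phi_l$ satisfy \eqref{vec}, and put $\tau=n^{-1-\eps/6}$. Then
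$$1_{\{w_l\ge\tau^2\}}\le\sum_j(1+g_j^2)\min\big(1,\sqrt{b_j}\,|\phi_l(j)|/\tau\big).$$
Use \eqref{key1}, then \eqref{tail} (here $\beta<1/2$), and then Jensen's inequality:
$$
\E'\big[f_\la1_{\{w_l\ge\tau^2\}}\big]\le\frac C{n\tau^\al}\sum_j|\phi_l(j)|^\al\le Cn^{-\al\eps/6}.
$$
By Theorem \ref{thm2}, with probability tending to one at most $n^{2\delta}$ of the $\mu_l$ lie within $\eta$ of $\la$. Since $2\delta<\al\eps/6$ and $n^{2\delta}\tau^2<n^{-2-2\delta}$, assertion \textbf{A3} follows.

\subsubsection{Proof of \textbf{A4}}

We have $\|M(z)h\|\le V^{1/s}$, and $V$ is tight by \eqref{V}. Hence by \eqref{gap}, with probability tending to one,
\begin{equation}\label{Mh}
\|M(\la)h\|\le(1+n^{2\delta})\|M(z)h\|\le n^{3\delta}.
\end{equation}
The resolvent identity then gives $|Q(\la)-Q(z)|\le\eta n^{6\delta}\to0$. By \textbf{A1} and Proposition \ref{row}(1), $Q(\la)-Q^d(z)\to0$ in probability.

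Let $F$ be the function of Proposition \ref{key} for the real matrix $M(\la)$. Since $\Im Q^d\ge0$, we have $\E|F(t)-F^d(t)|\to0$ for $t>0$. Therefore
$$\E'F(t)\to e^{-\Gamma(1-\beta)t^\beta y(E)}\ \text{ in }L_1,\qquad\limsup\E|F(T)|\le e^{-cT^\beta|y(E)|}.$$
Also $\chi(t)\to1$ and $\Re y(E)>0$. Apply \eqref{key2} given $H'$, and let first $n$ and then $T$ tend to infinity. The limit of $\E'f_\la$ in $L_1$ is $\pi^{-1}\Re\Psi_1(E,y(E))=\rho(E)$.

\subsection{End of the proof of Theorem \ref{thm1}}

The sequence $\la\to E$ was arbitrary, so the estimates above are uniform over any shrinking interval.

(1) We use Chen's characterization of the Poisson law \cite{Chen}. Let $J_1,\dots,J_r$ be disjoint intervals obtained from fixed bounded intervals by the map $x\mapsto E+x/n$. Let $\mathbf N$ and $\mathbf N'$ be the vectors of eigenvalue counts of $H$ and $H'$ in these intervals. By the inertia formula for the Schur complement, for real $e$, almost surely,
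\begin{equation}\label{inertia}
\#\{\la_k<e\}=\#\{\mu_l<e\}+1_{\{D(e)<0\}},\qquad D(e)=H_{11}-e-Q(e).
\end{equation}
For endpoints $e,e'$ of the intervals, \eqref{Mh} gives $D(e)-D(e')\to0$ in probability. By \eqref{ball}, $\P(|D(e)|\le u)\le Cu$. So all the $D(e)$ have the same sign with probability tending to one, and
\begin{equation}\label{same}
\P(\mathbf N\ne\mathbf N')\to0 .
\end{equation}

Now let $\la_k\in J_i$. Since $D(\la_k)=0$, we have $D(e)=(\la_k-e)R(\la_k,e)$, where
$$
R(\la,e)=1+\sum_l\frac{w_l}{(\mu_l-\la)(\mu_l-e)} .
$$
If $R(\la_k,e)>0$ for every endpoint $e$, then \eqref{inertia} shows that $\mathbf N=\mathbf N'+\mathbf e_i$, where $\mathbf e_i$ is the $i$-th unit vector.

Only the $\mu_l$ between $\la$ and $e$ give negative terms in $R(\la,e)$. Hence $R(\la,e)>0$ outside $\mathcal B$ and the events \eqref{gap} for $x=\la,e$. By \textbf{A3}, $\E[f_\la1_{\{R(\la,e)\le0\}}]\to0$ uniformly in $\la\in J_i$.

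Fix $\mathbf k\in\mathbb Z_+^r$. By exchangeability, \eqref{avg}, \textbf{A4} and \eqref{same},
\begin{align*}
(k_i+1)\P(\mathbf N=\mathbf k+\mathbf e_i)
&=n\,\E\sum_{\la_k\in J_i}\psi_k(1)^2\,1_{\{\mathbf N=\mathbf k+\mathbf e_i\}}\\
&=n\int_{J_i}\E\big[f_\la1_{\{\mathbf N'=\mathbf k\}}\big]\,d\la+o(1)\\
&=\rho(E)\,n|J_i|\,\P(\mathbf N=\mathbf k)+o(1).
\end{align*}
The vectors $\mathbf N$ are tight by Theorem \ref{thm2}. The recursion forces every limit law to be the product of Poisson laws with means $\rho(E)n|J_i|$. This proves (1).

(2) By exchangeability and \eqref{avg}, the quantity to be estimated is the average over $\la\in I_n$ of
$$\E\big[f_\la1_{\{1+\|M(\la)h\|^2\ge1/u\}}\big].$$
Outside $\mathcal B$ and the event \eqref{gap}, the $\mu_l$ within $\eta$ of $\la$ contribute at most $1$ to $\|M(\la)h\|^2$. The others contribute at most $2\|M(z)h\|^2$. Thus $1+\|M(\la)h\|^2\le4V^{2/s}$. By \textbf{A3}, \eqref{V} and Markov's inequality, the expectation is at most $Cu^{\beta/2}+o(1)$. \qed

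\subsection{Proof of Theorem \ref{thm2}}\label{s34}

We follow the induction of Combes, Germinet and Klein \cite{CGK}, deleting a row instead of changing a diagonal entry. Let $N^{(i)}$ count the eigenvalues in $I$ of the matrix $H^{(i)}$ obtained by deleting row and column $i$. Put $\nu_i=\sum_{\la_k\in I}\psi_k(i)^2$, and write $(N)_r$ for the falling factorial. We have $N(I)=\sum_i\nu_i$, and $N(I)-1\le N^{(i)}$ by interlacing. Hence
$$(N(I))_r\le\sum_i\nu_i\,(N^{(i)})_{r-1}.$$
Formula \eqref{avg} holds for any scales $\sigma_{ij}$. With \eqref{key1} it gives $\E[\nu_i\mid H^{(i)}]\le C\int_I|x|^{-1}dx$. Induction on $r$ completes the proof. \qed

\section{Self-normalization of a quadratic form and the density bound}\label{s4}

\subsection{The main statement and its origin}

Absorbing the $\sigma_j$ into $M$, we may assume that $h_j=\sqrt{a_j}\,g_j$. Put $A=\operatorname{diag}(a_j)$. Let $\xi_k$ and $v_k$ be the eigenvalues and unit eigenvectors of $W=A^{1/2}MA^{1/2}$. Then
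$$
F(t)=\prod_k(1-2it\xi_k)^{-1/2},
$$
and $|F|$ decreases on $[0,\infty)$. The Gaussian representation of stable quadratic forms has been used for L\'evy matrices before \cite{BG13}. The additional fact we need is that the curve $F$ has bounded expected length.

\begin{thm}\label{thm3}
There is $C$, depending only on the law of $a$, such that for all $M$, $j$ and $T\ge0$,
$$
\E\int_T^\infty|F'(t)|\,dt\le C\,\E|F(T)|,\qquad\E\Big[\int_0^\infty|F'(t)|\,dt\ \Big|\ a_j\Big]\le C .
$$
\end{thm}

The function $tF'(t)$ is the derivative with respect to the scale of $Q$. We shall write it as a sum of terms that are linear in the small $a_j$, whereas the decay of $|F|$ is only guaranteed to be quadratic in them. For constant $a_j$ the first sum can dominate the second, and the theorem fails already for $M=I$. For heavy-tailed $a_j$ the two sums balance, provided that the large $a_j$ are kept in both. This is the mechanism of \cite[Lemma 4.2 and Remark 4.1]{IKM}. Here it takes the following form.

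\begin{lem}\label{bal}
For all $x\ge0$,
$$\E\frac{xa}{(1+xa)^{3/2}}\le C\,\E\frac{(xa)^2}{(1+xa)^{5/2}} .$$
\end{lem}

\begin{proof}
For small $x$, the left side is at most $\E\min(xa,1)\le Cx^\beta$, because $\beta<1$. The right-hand expectation is at least $c\,\P(1<xa\le2)\ge cx^\beta$ by \textbf{H1}. For $x\ge1$, the left side is at most $x^{-1/2}\E a^{-1/2}$, and the right-hand expectation is at least $x^{-1/2}\E[a^2(1+a)^{-5/2}]$. In the remaining range both sides are continuous and positive.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Let $Z=I-2itW$. Let $Z_l$ and $F_l$ be the versions of $Z$ and $F$ with the index $l$ deleted, and put $d_l=(\sqrt{a_k}M_{kl})_{k\ne l}$. The Schur complement formula gives
$$
(Z^{-1})_{ll}=\frac1{1+z_l},\qquad z_l=a_l\big(-2itM_{ll}+4t^2d_l^\top Z_l^{-1}d_l\big),\qquad|F|=\frac{|F_l|}{|1+z_l|^{1/2}}.
$$
Neither $F_l$ nor $z_l/a_l$ depends on $a_l$. The real part of $Z_l^{-1}$ is positive definite, so $\Re z_l\ge0$. Thus $(1+|z_l|)/\sqrt2\le|1+z_l|\le1+|z_l|$. Differentiating $\det Z$, we get
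$$
\frac{tF'}F=-\frac12\tr(I-Z^{-1})=-\frac12\sum_l\frac{z_l}{1+z_l}.
$$
Since $\Re\,(z_l/(1+z_l))\ge|z_l|^2/|1+z_l|^2$, it follows that
\begin{equation}\label{two}
t|F'|\le C\sum_l\frac{|F_l||z_l|}{(1+|z_l|)^{3/2}},\qquad
-t\frac d{dt}|F|\ge\frac12\sum_l\frac{|F_l||z_l|^2}{(1+|z_l|)^{5/2}}.
\end{equation}
Average the $l$-th terms over $a_l$, and apply Lemma \ref{bal} with $x=|z_l|/a_l$. This gives $\E|F'|\le C\,\E(-\frac d{dt}|F|)$. Integration over $[T,\infty)$ proves the first assertion.

Given $a_j$, the same argument controls all terms with $l\ne j$. For the remaining term we use
$$\frac{z_j}{1+z_j}=\sum_kv_k(j)^2\frac{-2it\xi_k}{1-2it\xi_k},\qquad|F|\le(1+4t^2\xi_k^2)^{-1/4}.$$
These give the deterministic bound
$$
\int_0^\infty|F|\Big|\frac{z_j}{1+z_j}\Big|\frac{dt}t\le\int_0^\infty\frac{du}{(1+u^2)^{3/4}}<\infty .\qed
$$

\subsection{Proof of Proposition \ref{key}}

The function $\chi(t)=\E e^{-t^2\sigma_0^2a/2}$ decreases from $1$ to $0$ on $[0,\infty)$, and it is integrable by \textbf{H2}. For an absolutely continuous $\Phi$ of bounded variation, integration by parts gives
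\begin{equation}\label{parts}
\Big|\int_T^\infty e^{i\la t}\chi\Phi\,dt\Big|\le\frac1{|\la|}\Big(2\sup_{t\ge T}|\Phi|+\int_T^\infty|\Phi'|\,dt\Big).
\end{equation}
By Fourier inversion, $\E f(\la+Q)=\pi^{-1}\Re\int_0^\infty e^{i\la t}\chi\,\E F\,dt$. So \eqref{key2} follows from \eqref{parts} and Theorem \ref{thm3}.

The left side of \eqref{key1} is the same integral with $\E F$ replaced by
$$
\Phi(t)=\E\big[(1+g_j^2)e^{itQ}\mid a_j\big]=\E\Big[F(t)\Big(1+\sum_k\frac{v_k(j)^2}{1-2it\xi_k}\Big)\,\Big|\,a_j\Big].
$$
The sum over $k$ has modulus at most $1$ and total variation at most $\pi/2$ on $[0,\infty)$. By Theorem \ref{thm3}, the total variation of $\Phi$ is at most $C$. Apply \eqref{parts} with $T=0$. \qed

\appendix
\section{Proof of Proposition \ref{row}}

\emph{Proof of \eqref{crude}.} Put $x=b_j|m_j|$. We claim that
\begin{equation}\label{dom}
\E'\big[|g_j|^s|\zeta|^{-r}\mid b_j\big]\le C\min(1,x^{-1/2}),\qquad 1/2<r<1 .
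\end{equation}
The bound by $C$ follows from \eqref{ball}. For the other bound, complete the square in $h_j$:
$$|\zeta|=x\,|g_j-t_+||g_j-t_-|,\qquad d:=|t_+-t_-|=2(|\zeta_1|/x)^{1/2}.$$
Here $t_\pm\in\C$ do not depend on $g_j$. The variable $\zeta_1$ has the same form as $\zeta$, with the complex symmetric matrix $(M_{kl}-M_{kj}M_{jl}/M_{jj})_{k,l\ne j}$ in place of $M$. It therefore satisfies \eqref{ball}.

For real $t$, the larger of $|t-t_\pm|$ is at least $d/2$. Hence
$$\int_\R|t-t_+|^{-r}|t-t_-|^{-r}dt\le Cd^{1-2r}.$$
The left side of \eqref{dom} is thus at most $Cx^{-1/2}\E'|\zeta_1|^{1/2-r}\le Cx^{-1/2}$. Multiplying \eqref{dom} by $b_j^{s/2}$ and applying \eqref{tail}, we get \eqref{crude}.

\medskip

(1) The event $\max_j|h_j|>R$ has probability at most $CR^{-\al}$. The variables $h_j1_{\{|h_j|\le R\}}$ are independent and centred, with variance at most $C_R/n$. After this truncation, the second moment of $Q-Q^d$ is at most
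$$\frac{C_R}{n^{2}}\sum_{j,l}|M_{jl}|^2=\frac{C_R\Im\tr M}{n^2\Im z}\to0 .$$
Thus $Q-Q^d\to0$ in probability.

By \textbf{H1} and dominated convergence, uniformly as $w\to0$ with $\Re w\ge0$,
$$
1-\E e^{-wX^2}=\int_0^\infty\frac{w\,\P(a>x)}{(1+2xw)^{3/2}}\,dx\sim\Gamma(1-\beta)w^\beta .
$$
We have $\max_j|m_j|=o(n)$ and $n^{-1}\sum_j|m_j|^\beta\le C\Re Y'\le C$. Taking the product over $j$ with $w=tn^{-2/\al}m_j$ gives the limit of $\E F^d(t)$. Moreover, for large $n$,
$$
\E|F^d(t)|\le\prod_j\E(1+4t^2b_j^2|m_j|^2)^{-1/4}\le\prod_j\big(1-cn^{-1}(t|m_j|)^\beta\big)\le e^{-ct^\beta|Y'|}.
$$

(2) The variables $Q^d$ are tight, because
$$\E\min(1,|Q^d|/R)\le CR^{-\beta}n^{-1}\sum_j|m_j|^\beta.$$
So $\zeta$ is tight. By (1), any limit in law $\zeta_\infty$ has $\Re\zeta_\infty\ge0$ and
$$\E e^{-t\zeta_\infty}=\exp\big(itz_\infty-\Gamma(1-\beta)t^\beta y\big),\qquad t>0.$$
Hence $\E(\zeta_\infty+u)^{-r}=\Psi_r(z_\infty+iu,y)$ for $u>0$. The uniform integrability supplied by \eqref{ball} allows us to let $u\to0$, and it gives $\E\zeta^{-r}\to\Psi_r(z_\infty,y)$.

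\medskip

(3) Take any sequence $j=j(n)$, and let $\zeta_0$ be $\zeta$ with $h_j$ set to zero. The arguments for (1) and (2) apply to $\zeta_0$, since $n^{-1}|m_j|^\beta\to0$. Passing to a subsequence, we may assume that $\arg m_j\to\varphi$ and that $\zeta_0$ converges in law to $\zeta_\infty$, with $\E\zeta_\infty^{-\al}=\Psi_\al(z_\infty,y)$.

Put $\nu_n(dx)=n|m_j|^{-\beta}\P(b_j|m_j|\in dx)$. Then
$$
n|m_j|^\theta\,\E\big[\zeta^{-p}|h_j|^s\big]=\int x^{s/2}\,\E\big[|g_j|^s\zeta^{-p}\mid b_j|m_j|=x\big]\,\nu_n(dx).
$$
By \textbf{H1}, $\nu_n((x,\infty))\le Cx^{-\beta}$ and $\nu_n((x,\infty))\to x^{-\beta}/\E|g|^\al$. Given $b_j|m_j|=x$,
$$
\zeta=\zeta_0+e^{i\arg m_j}xg_j^2-2i\sqrt x\,g_j|m_j|^{-1/2}\sum_{l\ne j}M_{jl}h_l .
$$
By \eqref{schur}, $|m_j|^{-1}\sum_l|M_{jl}|^2\le1/\Im z=o(n)$. The truncation used in (1) then shows that the last term tends to zero in probability, locally uniformly in $x$.

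Estimate \eqref{dom}, for $r=p$ and for a slightly larger $r$, provides uniform integrability and controls the ranges $x\to0$ and $x\to\infty$. Substituting $t=xg_j^2$, we find that the limit equals
$$
\beta\,\E\int_0^\infty t^{\theta-1}(\zeta_\infty+e^{i\varphi}t)^{-p}\,dt=\beta B(\theta,\al)\,e^{-i\theta\varphi}\,\E\zeta_\infty^{-\al}.
$$
Here we used $p-\theta=\al$ and the beta integral, extended to the closed right half-plane by analyticity and continuity. Fubini's theorem applies because $p<1$ and
$$\int_0^\infty t^{\theta-1}\big||w|-t\big|^{-p}dt=C|w|^{-\al}.\qed$$

\end{document}
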